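# Singular integrals along Lipschitz fields of hyperplanes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Hörmander–Mihlin singular integral, taken along a Lipschitz field of hyperplanes in $\mathbb R^n$ and truncated at the reciprocal of the Lipschitz constant, is bounded on $L^p(\mathbb R^n)$ for $2\le p<\infty$. This establishes Stein's conjecture in codimension one, in every dimension. For such fields it removes the band limitation from the theorem of Bakas, Di Plinio, Parissis and Roncal, and it strengthens their endpoint estimate. For measurable fields we extend their theorem to the optimal logarithmic modulus of continuity of the multiplier family.

## 1. Introduction

Let $n=d+1\ge2$. We identify an oriented hyperplane $\sigma\subset\mathbb R^n$ with its unit normal, and measure distances accordingly. For a function $m$ on $\mathbb R^d$ put
$$\|m\|_{\mathcal M_A}=\sup_{|\alpha|\le A}\sup_{\eta\neq0}|\eta|^{|\alpha|}|\partial^\alpha m(\eta)|,\qquad \widehat{\mathscr K}=m .$$
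Write $e(s)=e^{2\pi is}$ and let $\Pi_\sigma$ be the orthogonal projection on $\sigma$. Each linear isometry $O:\sigma\to\mathbb R^d$ gives a singular integral along $\sigma$,
$$T_mf(x;\sigma,O)=\int m(O\Pi_\sigma\xi)\widehat f(\xi)e(x\cdot\xi)\,d\xi=\int_{\mathbb R^d}f(x-O^{-1}v)\mathscr K(v)\,dv .$$

Let $P_0$ be a smooth Fourier cutoff to an annulus $|\xi|\sim1$. Consider a family of multipliers with
$$\|m_\sigma\|_{\mathcal M_A}\le1,\qquad \|m_\sigma-m_\rho\|_{\mathcal M_A}\le \log^{-s}\big(e+\operatorname{dist}(\sigma,\rho)^{-1}\big).\tag{1.1}$$
The main theorem of Bakas, Di Plinio, Parissis and Roncal [BDPR] says that, when $s=1$, the operator
$$f\mapsto \sup_{\sigma,O}|T_{m_\sigma}P_0f(\cdot\,;\sigma,O)|\tag{1.2}$$
is of weak type $(2,2)$ and is bounded on $L^p$ for $2<p<\infty$. Kakeya sets prevent the removal of $P_0$. The conjecture of Stein which underlies [BDPR] predicts that $P_0$ can be removed if $\sigma$ depends on $x$ in a Lipschitz way and the kernel is truncated. Our main result confirms this.

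**Theorem 1.1.** *There are $A,c>0$, depending only on $n$, with the following property. Let $x\mapsto\sigma(x)$ be a Lipschitz field of hyperplanes. Suppose that $\|m\|_{\mathcal M_A}\le1$ and that $\mathscr K$ is supported in $\{|v|\le c/\mathrm{Lip}(\sigma)\}$. Then, for Schwartz functions $f$,*
$$\Big\|\sup_O|T_mf(x;\sigma(x),O)|\Big\|_{L^p(dx)}\le C_{n,p}\|f\|_p,\qquad 2\le p<\infty .$$

**Corollary 1.2.** *Let $\mathscr K$ be smooth away from $0$, with $|\partial^\alpha\mathscr K(v)|\lesssim_\alpha|v|^{-d-|\alpha|}$ and with bounded integrals over the annuli centered at $0$. Then the same estimate holds for the kernel $\mathscr K1_{\{\varepsilon<|v|<c/\mathrm{Lip}(\sigma)\}}$, uniformly in $\varepsilon$. In particular, the truncated Hilbert transform along a Lipschitz unit vector field in the plane is bounded on $L^p$ for $2\le p<\infty$.*

The first part of the proof also settles which exponents are admissible in (1.1).

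**Theorem 1.3.** *For $A=A(n)$ and $s=\frac12$, condition (1.1) implies that (1.2) is of weak type $(2,2)$ and bounded on $L^p$, $2<p<\infty$, uniformly in the family. If $0<s<\frac12$, there is no uniform weak type $(p,p)$ bound for any $p<\infty$.*

We do not obtain the range $p<2$ in Theorem 1.1. Nor do we bound the maximal truncations, which would imply Zygmund's differentiation conjecture.

The proof of Theorem 1.1 rests on a logarithmic improvement of the weak $L^2$ estimate on one frequency band. A covering lemma shows that the weak estimate can be saturated only where many wave packets add up in phase. The Lipschitz condition forces the directions of these packets into a hierarchy of widely separated clusters. A fourth moment inequality, iterated along this hierarchy, shows that such coherence is rare.

The planar single annulus theorem is due to Lacey and Li [LL1]. In [LL2] they bounded a Lipschitz Kakeya maximal function and obtained conditional results on Stein's conjecture. Unconditional $L^p$ bounds were known under structural assumptions, for example for analytic fields [SS] and for fields depending on one variable [BT]. Hyperplane fields independent of the last variable are treated in [Fl]. Di Plinio, Guo, Thiele and Zorin-Kranich [DGTZ] reduced the Lipschitz problem to estimates on frequency bands.

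The closest earlier work is the recent preprint of OpenAI [OAI], which proves the case $n=2$, $p=2$, $\mathscr K(v)=1/v$ of Corollary 1.2. We use no result of that paper, but the following steps of our argument have planar counterparts there and should be credited to it: the logarithmic restricted estimate, the removal of long scales, the count of popular directions, and the iteration of an exponential sum inequality with constant one. Our iteration is organized differently. We separate the trees by random sampling, in the spirit of Fefferman [Fe], and then telescope along a tree of clusters attached to each point. This works for all kernels and dimensions. The passage to $p>2$ adapts the localization method of Bateman and Thiele [BT].

### Structure of the paper

Section 2 contains covering arguments. Section 3 reduces the theorems to three estimates on one band. Sections 4 and 5 contain the time-frequency analysis, which follows the scheme of [LT, LL1, BDPR]. Sections 6 and 7 prove the logarithmic improvement. Section 8 gives the counterexample in Theorem 1.3.

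## 2. Geometric preliminaries

Write $x=(y,z)$ and $\xi=(\eta,\tau)$ in $\mathbb R^d\times\mathbb R$, and $\langle z\rangle=1+|z|$. The uncentered maximal operators in $y$ and in $z$ are $M$ and $M_z$. A cube $I\subset\mathbb R^d$ has center $y_I$ and side $\ell(I)$, and $\chi_I=(1+|y-y_I|/\ell(I))^{-1}$. We use $3^d$ shifted dyadic grids such that, if $2^j>3\ell(I)$, then $I$ lies in a cube of side $2^j$ from one of them.

We need two classical facts. Suppose that $\kappa_I\ge0$ are indexed by dyadic cubes of side at most $\ell(I_0)$, and that $\sum_{I\subset I'}\kappa_I|I|\lesssim|I'|$ for all dyadic $I'$. The Carleson embedding theorem gives
$$\Big\|\sum\kappa_I\chi_I^{d+1}\Big\|_{L^p(I_0)}\lesssim_p|I_0|^{1/p},\qquad1\le p<\infty.\tag{2.1}$$
If all the cubes lie in $I_0$, the norm may be taken over $\mathbb R^d$. Next, for disjoint subsets $Y_i$ of a cube $J$, Fefferman and Stein [FS] proved
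$$\Big|\Big\{y\in J:\sum_i(M1_{Y_i})^2>s\Big\}\Big|\le Ce^{-cs}|J|.\tag{2.2}$$

A *box* is a set $R=\{y\in J_R,\ |z-L_R(y)|<w_R\}$. Here $J_R$ is a cube, $L_R$ is affine with gradient $a_R$, and $w_R$ is the *width*.

Given finitely many boxes with bases in one dyadic grid, list them by decreasing $\ell(J_R)$. *Select* $R$ unless $M_z(\sum1_{R'})\ge c_0$ on all of $R$, where the sum runs over the boxes selected before $R$ and $c_0$ is a small dimensional constant. The weak $(1,1)$ bound for $M_z$ gives
$$\Big|\bigcup R\Big|\lesssim\sum_{R\text{ selected}}|R|.\tag{2.3}$$
Let $R$ be selected, and let $R_i$ be earlier selected boxes with $J_{R_i}\supset J_R$. If, over $J_R$, all the $R_i$ and $R$ lie within vertical distance $\Delta$ of one affine graph, then the selection rule gives
$$\sum_i w_{R_i}\le c_0\Delta.\tag{2.4}$$

Let $a:\mathbb R^n\to\mathbb R^d$ be Borel and let $G\subset\mathbb R^n$. Put
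$$\mathcal E(R)=\{x\in R:|a(x)-a_R|\le w_R/\ell(J_R)\},\qquad G_\mu=\bigcup\{R:|G\cap\mathcal E(R)|>\mu|R|\},$$
where the union is over all boxes. The next lemma extends a covering lemma of [BT].

**Lemma 2.1.** *For $\varepsilon>0$ and $0<\mu\le1$ we have $|G_\mu|\lesssim_\varepsilon\mu^{-1-\varepsilon}|G|$.*

*Proof.* After enlarging bases and widths by constant factors, it suffices to consider finitely many boxes with bases in one grid. Run the selection.

Let $R'$ be selected before $R$, with $\mathcal E(R')\cap\mathcal E(R)\ne\emptyset$. Over $J_R$, the box $R'$ lies within $C(w_R+w_{R'})$ of $L_R$. Hence (2.4) gives $w_{R'}\le w_R$, and then $\sum_{R'}w_{R'}\lesssim w_R$, the sum being over all such $R'$.

For boxes $R_1,\dots,R_j$ selected in this order, $|\bigcap_i\mathcal E(R_i)|\le2w_{R_1}|J_{R_j}|$. Summing successively over $R_1,R_2,\dots$ gives $\int(\sum1_{\mathcal E(R)})^k\lesssim_k\sum|R|$ for every integer $k\geq 2$. Since $\mu\sum|R|\lesssim\int_G\sum1_{\mathcal E(R)}$, Hölder's inequality gives $\sum|R|\lesssim\mu^{-k/(k-1)}|G|$. Now use (2.3). ∎

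## 3. Removing the rotations and summing the bands

### 3.1. Slope coordinates

By finite splitting and rotation, we may assume that all hyperplanes have the form $\{(v,a\cdot v)\}$ with $|a|\le1$. A Lipschitz slope function defined on a subset extends to a Lipschitz map from $\mathbb R^n$ to the unit ball.

We have $O\Pi_\sigma\xi=Q(\eta+\tau a)$ for a matrix $Q$ with singular values in $[2^{-1/2},1]$. Sobolev embedding in $Q$ bounds the supremum over $Q$ by an integral, over a neighborhood of this compact set, of the operators with multipliers $\partial_Q^\alpha[m(Q\,\cdot)]$, $|\alpha|\le d^2$. Up to constants and a loss of $d^2$ derivatives, these satisfy the original hypotheses. By Minkowski's inequality it suffices to study
$$T_{m,a}f(x)=\int m(\eta+\tau a(x))\widehat f(\xi)e(x\cdot\xi)\,d\xi=\int f(y-v,z-a(x)\cdot v)\mathscr K(v)\,dv .$$

For Theorem 1.3, the function $a$ is Borel and $m=m_{a(x)}$. Extending the family by projection on the unit ball, we may assume
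$$\|m_a\|_{\mathcal M_A}\le1,\qquad\|m_a-m_{a'}\|_{\mathcal M_A}\le\log^{-1/2}(e+|a-a'|^{-1}),\qquad a,a'\in\mathbb R^d.\tag{3.1}$$
For Theorem 1.1, the multiplier is fixed, and for some $D>0$
$$\operatorname{supp}\mathscr K\subset\{|v|\le D\},\qquad|a(y,z)-a(y,z')|\le\frac{|z-z'|}{100D}.\tag{3.2}$$
A change of variables in $z$ then shows that
$$\|f(y-v,z-a(x)\cdot v)\|_{L^p(dx)}\lesssim\|f\|_p,\qquad|v|\le10D,\quad1\le p\le\infty.\tag{3.3}$$
By (3.3), sharp truncations may be replaced by smooth ones. The latter have uniformly bounded Mihlin norms, so Corollary 1.2 follows from Theorem 1.1.

### 3.2. Estimates on one band

Fix $\varpi\in C_c^\infty(\{\frac18<\tau<\frac14,\ |\eta|<4\tau\})$. Let $T$ be $T_{m,a}$ precomposed with the Fourier multiplier $\varpi$.

**Proposition 3.1.** *Under (3.1), $T$ is of weak type $(2,2)$ and bounded on $L^p$ for $2<p<\infty$.*

**Proposition 3.2.** *Under (3.2), for every $B\ge1$, $H>0$ and $|g|\le1_E$,*
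$$|\{|T^*g|>H\}|\lesssim_BH^{-2}\langle\log H\rangle^{-B}|E|.$$

**Proposition 3.3.** *Under (3.2), $T$ is bounded on $L^2$. Moreover, for all $G$, $\varepsilon>0$ and $0<\mu\le1$,*
$$\|1_GT1_{\mathbb R^n\setminus G_\mu}\|_{2\to2}\lesssim_\varepsilon\mu^{1/2-\varepsilon}.$$

Proposition 3.1 gives the positive part of Theorem 1.3. Indeed, the part of $P_0$ in the region $|\eta|\ge2|\tau|$ contributes an operator dominated by the Hardy–Littlewood maximal function. The rest is a finite sum of dilates and reflections of symbols like $\varpi$.

### 3.3. Proof of Theorem 1.1

We use [DGTZ, Theorem 1.1], which is the following statement. Let $\Psi,\psi$ be Schwartz functions on $\mathbb R$. Suppose that $\widehat\Psi$ is supported in $\pm[1,1.01]$, and that $\widehat\psi$ equals $1$ on $\pm[0.99,1.03]$ and vanishes outside $\pm[0.98,1.04]$. Let $\Psi_k,Q_k$ denote convolution with their $L^1$-normalized dyadic dilates. If $\mathrm{Lip}(\phi)\le\frac1{100}$, then
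$$\Big\|\sum_k\big|(1-Q_k)[(\Psi_kf)(\cdot+\phi(\cdot))]\big|\Big\|_p\lesssim_p\mathrm{Lip}(\phi)\|f\|_p,\qquad1<p<\infty.\tag{3.4}$$

By mollification we may assume that $\mathscr K$ is smooth. It satisfies $|\mathscr K(v)|\lesssim|v|^{-d}$. On the cone $|\eta|\ge2|\tau|$, the symbol $m(\eta+\tau a)$ and its derivatives in $a$ satisfy Mihlin estimates in $\mathbb R^n$. Sobolev embedding in $a$ disposes of this part. We may therefore precompose with a smooth homogeneous cutoff to $|\eta|<3|\tau|$.

The identity is a sum of finitely many dilates of an operator $\sum_k\Psi_k$ acting in $z$. Apply (3.4) for fixed $y,v$, with $\phi=-a(y,\cdot)\cdot v$. Since $\int|\mathscr K(v)||v|D^{-1}dv\lesssim1$, the operator $\sum_k(1-Q_k)T_{m,a}\Psi_k$ is bounded on $L^p$. By Littlewood–Paley theory it remains to prove
$$\Big\|\Big(\sum|T_kf_k|^2\Big)^{1/2}\Big\|_p\lesssim\Big\|\Big(\sum|f_k|^2\Big)^{1/2}\Big\|_p,\tag{3.5}$$
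where $T_k$ is defined like $T$ with a dilate of $\varpi$. Negative $\tau$ is handled by reflection. Condition (3.2) and the definition of $G_\mu$ are covariant under dilations, so Proposition 3.3 applies to every $T_k$ with the same sets $G_\mu$. This proves (3.5) for $p=2$.

For $p>2$, let $\|(f_k)\|_{\ell^2}\le1_F$ and $\|(g_k)\|_{\ell^2}\le1_G$. Put $F_j=F\cap G_{2^{-j-1}}\setminus G_{2^{-j}}$ for $j\ge0$. Note that $G_1=\emptyset$, and that the part of $F$ outside all the $G_\mu$ contributes nothing. Proposition 3.3 and Lemma 2.1 give
$$\sum_k|\langle T_kf_k,g_k\rangle|\lesssim\sum_j2^{-j(\frac12-\varepsilon)}|F_j|^{\frac12}|G|^{\frac12}\lesssim\sum_j2^{-j(\frac12-\varepsilon)+j(1+\varepsilon)(\frac12-\frac1p)}|F|^{\frac1p}|G|^{\frac1{p'}}.$$
The series converges for small $\varepsilon$. Restricted type interpolation proves (3.5). ∎

## 4. Tiles and the model operator

A *plate* is a pair $P=(I_P,L_P)$. Here $I_P$ is a standard dyadic cube with center $y_P$ and side $\ell_P\ge1$, and $L_P$ is affine with gradient $a_P$. Put
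$$\kappa P=\{y\in\kappa I_P,\ |z-L_P(y)|<\kappa\},\qquad\chi_P=\Big(1+\frac{|y-y_P|}{\ell_P}+|z-L_P(y)|\Big)^{-1}.$$
A *tile* is a plate $t$ with $a_t\in(2\ell_t)^{-1}\mathbb Z^d$ and $L_t(y_t)\in\mathbb Z$.

Choose $\widehat\varphi$ supported in $\{\frac1{16}<\tau<\frac12,\ |\eta|_\infty<\tau\}$ and equal to $1$ on $\{\frac18\le\tau\le\frac14,\ |\eta|_\infty\le\frac\tau2\}$. Taking it in a Gevrey class, we arrange that $|\varphi|+|\nabla\varphi|\lesssim e^{-\sqrt{|x|}}$. Set
$$\varphi_t(x)=|I_t|^{-1/2}\varphi\big((y-y_t)/\ell_t,\ z-L_t(y)\big).$$
With $\zeta=-\eta/\tau$, the spectrum of $\varphi_t$ lies in $\{|\zeta-a_t|\le\sqrt d/\ell_t\}$.

Take smooth partitions of unity $\sum_{j\in\frac12\mathbb Z^d}\rho(\cdot-j)=1$ and $\sum_{\ell\in2^{\mathbb Z}}\psi(\ell\,\cdot)=1$. Here $\rho$ is supported in $[-\frac12,\frac12]^d$ and $\psi$ in $\{100d\le|\cdot|\le400d\}$. Define $\vartheta_t(\cdot,a;m)$ by applying to $\varphi_t$ the multiplier
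$$m(\eta+\tau a)\,\psi(\ell_t(a-\zeta))\,\rho(\ell_t(\zeta-a_t))\,\varpi(\xi).$$
Only scales $\ell\ge1$ occur when $|a|\le1$. For fixed $\ell_t$ and $a_t$, expand $\widehat f\,\overline{\widehat{\varphi_t}}$ in Fourier series on $\{|\eta+\tau a_t|_\infty<1/(2\ell_t),\ 0<\tau<1\}$. This gives
$$Tf(x)=\sum_t\langle f,\varphi_t\rangle\vartheta_t(x,a(x);m_{a(x)}).$$

Integrate by parts in the variables $(\ell_t(\eta+\tau a_t),\tau)$. With $N=20n$ and $A$ large, we obtain
$$|\vartheta_t|+|\partial_z\vartheta_t|+\ell_t^{-1}|\nabla_a\vartheta_t|\lesssim\|m\|_{\mathcal M_A}|I_t|^{-1/2}\chi_t^N.\tag{4.1}$$
Also, $\vartheta_t=0$ unless $50d\le\ell_t|a-a_t|\le500d$.

For a fixed power of two $C_1$, the ball $B(a_t,500d/\ell_t)$ lies in a cube $\omega_t$ of side $C_1/\ell_t$ from one of the shifted grids. By finite splitting we fix this grid. We also assume that distinct tile scales differ by a factor of at least $C_1^2$. For any plate $P$, let $\omega_P$ be the cube of this grid of side $C_1/\ell_P$ which contains $a_P$.

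Given $|g|\le1_E$, put $\gamma_t=\langle g,\vartheta_t(\cdot,a(\cdot);m_{a(\cdot)})\rangle$, so that
$$T^*g=\sum_t\gamma_t\varphi_t.$$
We prove uniform estimates for finite sets of tiles, with scales at most some number $\ell^*$. This suffices, because (5.5) below shows that the series converges unconditionally in $L^2$.

## 5. Trees, size and density

Write $t\prec P$ if
$$I_t\subset I_P,\qquad a_P\in\omega_t,\qquad|L_P(y_t)-L_t(y_t)|\le1.$$
A *tree* $\mathbf T$ with *top* $P$ is a set of tiles $t\prec P$. It has $O(1)$ tiles over each cube. For $\mathbf e\in\{\pm e_1,\dots,\pm e_d\}$, it is an *$\mathbf e$-tree* if $(a_P-a_t)\cdot\mathbf e\ge25\sqrt d/\ell_t$ for all its tiles. A tile of a tree is *lacunary* if it satisfies this inequality for some $\mathbf e$. For the other tiles, $\vartheta_t(\cdot,a_P;m)=0$.

When studying one tree we replace $z$ by $z-L_P(y)$. In these coordinates $\chi_t^2\lesssim\langle z\rangle^{-1}\chi_{I_t}$. For lacunary $t$ and fixed $z$, the spectrum of $\varphi_t(\cdot,z)$ lies in $|\eta|\sim1/\ell_t$. Orthogonality between scales therefore gives
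$$\int\Big|\sum_{t\text{ lacunary}}c_t\varphi_t(y,z)\Big|^2dy\lesssim\langle z\rangle^{-N}\sum|c_t|^2.\tag{5.1}$$
The same holds with $\vartheta_t(\cdot,a_P;m)$, or its derivative in $z$, in place of $\varphi_t$.

For a set of tiles $\mathbb P$ define
$$\operatorname{size}(\mathbb P)=\sup\Big(\frac1{|I_P|}\sum_{t\in\mathbf T}|\langle f,\varphi_t\rangle|^2\Big)^{1/2},\qquad\operatorname{dense}(\mathbb P)=\sup\frac1{|I_P|}\int_{E\cap\{a\in\omega_P\}}\chi_P^{n+2}.$$
The first supremum is over all $\mathbf e$-trees $\mathbf T\subset\mathbb P$, with top $P$. The second is over all plates with $\ell_P\le\ell^*$ and $t\prec P$ for some $t\in\mathbb P$.

A single tile is an $\mathbf e$-tree, so $|\langle f,\varphi_t\rangle|\le\operatorname{size}(\mathbb P)|I_t|^{1/2}$. Also $|\gamma_t|\lesssim\operatorname{dense}(\mathbb P)|I_t|^{1/2}$ and $\operatorname{dense}(\mathbb P)\lesssim1$. Finally $\operatorname{size}(\mathbb P)\lesssim\|f\|_\infty$: use the dual of (5.1) over $3I_P$, and decay elsewhere.

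### 5.1. Selection by density and by size

**Lemma 5.1.** *The tiles with $\operatorname{dense}(\{t\})>\mu$ can be partitioned into trees whose tops satisfy $\ell_P\le\ell^*$ and $\sum|I_P|\lesssim|E|/\mu$. For each top there is $1\le\kappa\lesssim1/\mu$ with*
$$|E\cap\{a\in\omega_P\}\cap\kappa P|\gtrsim\mu\kappa^n|I_P|.\tag{5.2}$$

*Proof.* Put $E_k(P)=E\cap\{a\in\omega_P\}\cap2^kP$. For each tile choose $P\succ t$ and $k\ge0$ with $|E_k(P)|\gtrsim\mu2^{k(n+1)}|I_P|$. Necessarily $2^k\lesssim1/\mu$.

For fixed $k$, greedily select plates with disjoint sets $E_k(P)$, by decreasing scale. Each plate $P'$ with this $k$ has $E_k(P')\cap E_k(P)\neq\emptyset$ for a selected $P$ with $\ell_P\ge\ell_{P'}$. If $t\prec P'$, then $\omega_P\subset\omega_t$, $I_t\subset C2^kI_P$ and $|L_t(y_t)-L_P(y_t)|\lesssim2^k$.

These tiles are covered by $O(2^{kn})$ trees with tops $(I,L_P+j)$, where $\ell(I)=\ell_P$. These tops satisfy (5.2) with $\kappa=C2^k$. Their total measure is $\lesssim\sum_k2^{-k}|E|/\mu$. ∎

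**Lemma 5.2.** *If $\operatorname{size}(\mathbb P)\le2\lambda$, one can remove trees with $\sum|I_P|\lesssim\lambda^{-2}\|f\|_2^2$ so that the remaining tiles have size at most $\lambda$.*

*Proof.* Treat each $\mathbf e$ in turn. Among the available $\mathbf e$-trees with $\sum|\langle f,\varphi_t\rangle|^2>\lambda^2|I_P|$, select one with $a_P\cdot\mathbf e$ within $1/\ell^*$ of the infimum. Remove all tiles with $I_t\subset I_P$, $a_P\in\omega_t$ and $|L_P(y_t)-L_t(y_t)|\le C_2$, where $C_2$ is large. They form $O(1)$ trees. Repeat.

Let $t,t'$ belong to selected trees with tops $P,P'$. We claim that
$$I_{t'}\subsetneq I_t,\quad|a_t-a_{t'}|\le6\sqrt d/\ell_{t'}\quad\Longrightarrow\quad|L_t(y_{t'})-L_{t'}(y_{t'})|>C_2/2.\tag{5.3}$$
Indeed, the separation of scales gives $|a_P-a_{t'}|\le7\sqrt d/\ell_{t'}$. Hence $a_P\in\omega_{t'}$ and $a_P\cdot\mathbf e<a_{P'}\cdot\mathbf e-1/\ell^*$, so $P$ was selected before $P'$. If the conclusion failed, $t'$ would have been removed at that time.

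Put $h_{\mathbf T}=\sum_{t\in\mathbf T}\langle f,\varphi_t\rangle\varphi_t$ and $h=\sum h_{\mathbf T}$, over the selected trees. Since $\lambda^2\sum|I_P|\le\langle h,f\rangle$, it suffices to prove $\|h\|_2^2\lesssim\lambda^2\sum|I_P|$. Pairs of tiles of equal scale satisfy this bound by Schur's test.

Fix $\mathbf T$ with top $P$. Let $h'$ be the part of $h$ coming from tiles with $\ell_{t'}\le\ell_P$ and $|a_{t'}-a_P|\le3\sqrt d/\ell_{t'}$. By the frequency supports, the pairs with $t\in\mathbf T$ and $\ell_{t'}<\ell_t$ contribute exactly $\langle h_{\mathbf T},h'\rangle$.

Group the tiles of $h'$ by the integer part of $L_{t'}(y_{t'})-L_P(y_{t'})$. By (5.3), the cubes in each group have bounded overlap. Thus (2.1) gives $\|h'(\cdot,z)\|_{L^2(I)}\lesssim\lambda|I_P|^{1/2}$ for every $z$ and every cube $I$ of side $\ell_P$. By (5.1) and decay,
$$\|h_{\mathbf T}(\cdot,z)\|_{L^2(I)}\lesssim\lambda\langle z\rangle^{-2}\chi_{I_P}(y_I)^{d+1}|I_P|^{1/2}.$$
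Therefore $|\langle h_{\mathbf T},h'\rangle|\lesssim\lambda^2|I_P|$. ∎

### 5.2. Estimates for one tree

**Lemma 5.3.** *Let $\mathbf T$ be a tree with top $P$ and density $\mu$. Suppose that $|c_t|\le\lambda|I_t|^{1/2}$ for all $t$, and $\sum_{t\text{ lacunary}}|c_t|^2\le\lambda^2|I_P|$. Then $\sum|c_t\gamma_t|\lesssim\lambda\mu|I_P|$.*

*Proof.* After changing the phases of the $c_t$, we must bound $\int_E|\sum c_t\vartheta_t(x,a(x);m_{a(x)})|\,dx$. Partition $\mathbb R^d$ into the maximal dyadic cubes $J$ such that $3J$ contains no $I_t$. Those with $\ell(J)\le\ell_P$ lie in $CI_P$, and there are $O(1)$ of each larger scale.

If $\ell_t\le\ell(J)$, then $I_t\cap3J=\emptyset$. Over $J$ these tiles contribute at most
$$C\lambda\mu\sum_t|I_t|\sup_J\chi_{I_t}^{d+1}\lesssim\lambda\mu\min\big(|J|,\ |I_P|\ell_P/\ell(J)\big).$$
The sum over $J$ is $O(\lambda\mu|I_P|)$.

Now suppose that some tile has $\ell_t>\ell(J)$, so that $J\subset CI_P$. The triple of the parent of $J$ contains some $I_{t_0}$. Let $J'\supset I_{t_0}$ be the smallest dyadic cube of side at least $2\ell(J)$, and put $P'=(J',L_P)\succ t_0$. By the separation of scales, $\omega_t\subset\omega_{P'}$ whenever $\ell_t>\ell(J)$. Moreover
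$$\int_{E\cap\{y\in J,\ a\in\omega_{P'}\}}\langle z\rangle^{-n-2}\lesssim\mu|J|.$$
It therefore suffices to bound the sum over $\ell_t>\ell(J)$, for $y\in J$, by $\langle z\rangle^{-n-2}(\lambda+\inf_J\Phi)$, where $\|\Phi\|_2\lesssim\lambda|I_P|^{1/2}$.

Put $a=a(x)$. The tiles with $a\in\omega_t$ are those with $\ell_t\le\ell(x)$, for some $\ell(x)\lesssim|a-a_P|^{-1}$. In the sum over $\ell(J)<\ell_t\le\ell(x)$ we make two replacements.

First replace $\vartheta_t(x,a;m_a)$ by $\vartheta_t(x,a_P;m_a)$. By (4.1), the error is $\lesssim\lambda\langle z\rangle^{-n-2}\sum_{\ell\le\ell(x)}\ell|a-a_P|\lesssim\lambda\langle z\rangle^{-n-2}$. Only lacunary tiles now remain.

Next replace $m_a$ by $m_{a_P}$. There are $O(\log(e+|a-a_P|^{-1}))$ scales in the sum. So (3.1) and the Cauchy–Schwarz inequality bound the error by $C\langle z\rangle^{-n-2}\inf_JS$, where
$$S^2=\sum_{t\text{ lacunary}}|c_t|^2|I_t|^{-1}\chi_{I_t}^{d+1},\qquad\|S\|_2\lesssim\lambda|I_P|^{1/2}.$$

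What remains is a difference of two smooth averages in $y$, at scales $\gtrsim\ell(J)$, of $F=\sum_{t\in\mathbf T}c_t\vartheta_t(\cdot,a_P;m_{a_P})$. It is bounded by $C\langle z\rangle^{-n-2}\inf_JMF^*$, where $F^*(y)=\sup_z\langle z\rangle^{n+2}|F(y,z)|$. Sobolev embedding in $z$ and (5.1) give $\|F^*\|_2\lesssim\lambda|I_P|^{1/2}$. Take $\Phi=S+MF^*$. ∎

**Lemma 5.4.** *Let $\mathbf T$ be a tree with top $P$, and let $h=\sum_{t\in\mathbf T}c_t\varphi_t$ with $|c_t|\le|\gamma_t|$. In the coordinates of the tree,*
$$\|h(\cdot,z)\|_{16}\lesssim e^{-c\sqrt{|z|}}|I_P|^{1/16},\qquad|h(y,z)|\lesssim e^{-c\sqrt{|z|}-c\sqrt{|y-y_P|/\ell_P}}\quad(y\notin3I_P).$$
*In particular, $\int_{\mathbb R^n\setminus\Lambda P}|h|\lesssim e^{-c\sqrt\Lambda}|I_P|$ for $\Lambda\ge1$.*

*Proof.* Apply Lemma 5.3 to the subtree $\{I_t\subset I\}$ with top $(I,L_P)$. Use the coefficients $|I_t|^{1/2}$ on the nonlacunary tiles, and then the coefficients $\gamma_t$ on the lacunary ones. This gives
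$$\sum_{\text{nonlacunary},\ I_t\subset I}|\gamma_t||I_t|^{1/2}\lesssim|I|,\qquad\sum_{\text{lacunary},\ I_t\subset I}|\gamma_t|^2\lesssim|I|.$$
The first estimate follows from (2.1), preceded in the lacunary case by the Littlewood–Paley inequality. The second follows by summing the tails of the $\varphi_t$. ∎

### 5.3. Proof of Proposition 3.1

Suppose that $\mathbb P$ is covered by trees with $\sum|I_P|\le V$. Iterate Lemma 5.2, and at each size use the cheaper of the two coverings. Lemma 5.3 gives
$$\sum_{\mathbb P}|\langle f,\varphi_t\rangle\gamma_t|\lesssim\operatorname{dense}(\mathbb P)\sum_{\lambda\in2^{\mathbb Z}}\lambda\min(\lambda^{-2}\|f\|_2^2,V)\lesssim\operatorname{dense}(\mathbb P)\|f\|_2V^{1/2}.\tag{5.4}$$
If $|f|\le1_F$, only $\lambda\lesssim1$ occur. The bound is then $\operatorname{dense}(\mathbb P)|F|^{1/p}V^{1/p'}$ for $p>2$.

Now sort an arbitrary $\mathbb P$ by density and use Lemma 5.1. We obtain
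$$\sum_{\mathbb P}|\langle f,\varphi_t\rangle\gamma_t|\lesssim\operatorname{dense}(\mathbb P)^{1/2}\|f\|_2|E|^{1/2}.\tag{5.5}$$
For $|f|\le1_F$ we obtain the bound $|F|^{1/p}|E|^{1/p'}$. Interpolation completes the proof. ∎

### 5.4. Proposition 3.2 implies Proposition 3.3

Suppose that a linear operator $S$ satisfies $|\{|Sg|>H\}|\le\Gamma H^{-2}\langle\log H\rangle^{-6}|E|$ whenever $|g|\le1_E$. Then $\|S\|_{2\to2}^2\lesssim\Gamma$. Indeed, write $g=\sum2^ig_i$ with $|g_i|\le1_{E_i}$ and $\sum4^i|E_i|\lesssim\|g\|_2^2$. Then
$$|\{|Sg|>C2^k\}|\le\sum_i|\{|Sg_i|>2^{k-i}\langle k-i\rangle^{-2}\}|\lesssim\Gamma\sum_i4^{i-k}\langle k-i\rangle^{-2}|E_i|,$$
and we sum against $4^k$. This proves the first assertion of Proposition 3.3.

For the second, let $E\subset G$, $\Lambda=\mu^{-\varepsilon}$ and $\mu_0=C\mu\Lambda^n$. Apply Lemma 5.1 at level $\mu_0$. For each top $P$, the box with graph $L_P$, base $\kappa\Lambda I_P$ and width $C_1\sqrt d\,\kappa\Lambda$ lies in $G_\mu$, by (5.2). Hence $\Lambda P\subset G_\mu$. Lemma 5.4 for these trees, and (5.5) for the other tiles, give
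$$|\{x\notin G_\mu:|T^*g|>H\}|\lesssim\big(e^{-c\sqrt\Lambda}\mu_0^{-1}H^{-1}+\mu_0H^{-2}\big)|E|.$$
This is $O(\mu_0H^{-2}|E|)$ if $\log H\le\Lambda^{1/3}$. For larger $H$, the same bound follows from Proposition 3.2 with $B=3/\varepsilon$.

Take a geometric mean with Proposition 3.2 for $B=6/\varepsilon$. The first paragraph then applies to $1_{\mathbb R^n\setminus G_\mu}T^*1_G$, with $\Gamma\lesssim\mu_0^{1-\varepsilon}$. Since $\varepsilon$ is arbitrary, we are done. ∎

## 6. Forests of thick plates

We begin the proof of Proposition 3.2. For $H\le H_0(n,B)$ it follows from the $L^{3/2}$ bound for $T^*$. So let $H$ be large. Choose a power of two $\Lambda\sim(\log H)^{B+3}$, and put
$$\mu=(\log H)^{-B},\qquad\nu=\mu\Lambda^{-d},\qquad b=\lceil\nu^{-2}\log^2H\rceil,$$
$$K_0=H^{100},\qquad K_1=K_0^{3b^2},\qquad K=K_1^{3b},\qquad W=K^{20},\qquad\delta=W^{-2}.$$
Write $X\lessapprox Y$ for $X\le C(\log H)^CY$, with $C=C(n,B)$. Note that $\log W\lessapprox1$. A function is *negligible* if its squared $L^2$ norm is $O(\mu|E|)$. Such functions may be discarded.

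### 6.1. Removing the long scales

Let $\phi$ be a smooth cutoff on $\mathbb R^d$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. The kernel $\mathscr K'$ of $m\,\phi(\delta D\,\cdot)$ satisfies $|\mathscr K'(v)|\lesssim(\delta D+|v|)^{-d}$.

Thus $\mathscr K'\phi(\cdot/2D)$ has $L^1$ norm $O(\log(1/\delta))$. By (3.3), its contribution to $T^*g$ is at most $H/10$ pointwise.

Since $\mathscr K$ is supported in $|v|\le D$, the kernel $\mathscr K'(1-\phi(\cdot/2D))$ is $\delta$ times an $L^1$-normalized Schwartz bump at scale $D$. Its multiplier has Mihlin norm $O(\delta)$, so its contribution is negligible by (5.5).

We may therefore replace $m$ by $m(1-\phi(\delta D\,\cdot))$ and take
$$\ell^*=100d\,\delta D.$$
Tiles of density at most $\mu$ are negligible by (5.5). Lemma 5.1 partitions the others into trees $\mathbf T_P$ with $\sum|I_P|\lessapprox|E|$.

For each top choose a cube $J_P\supset\Lambda I_P$ of side $4\Lambda\ell_P$ in a shifted grid. We treat each grid separately. By (5.2) and (3.2), the set
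$$Y_P=\{y\in J_P:\operatorname{dist}(a(y,L_P(y)),\omega_P)\le\Lambda/D\}$$
has measure $\gtrsim\nu|J_P|$.

Suppose that $J_P\subset J_{P'}$ and that $|L_P-L_{P'}|\le60W$ somewhere on $J_P$. For $y\in Y_P$, condition (3.2) and the bound $\ell(J_P)\lesssim\Lambda\delta D$ give
$$|a(y,L_{P'}(y))-a_P|\lesssim\Lambda/\ell(J_P)+\Lambda\delta|a_P-a_{P'}|.$$
Consequently, for $y\in Y_P$,
$$|a_P-a_{P'}|\ell(J_P)\ge W/\sqrt d\quad\Longrightarrow\quad|a(y,L_{P'}(y))-a_P|\le W^{-1/2}|a_P-a_{P'}|.\tag{6.1}$$

### 6.2. Grouping the tops

List the tops by decreasing scale. Say that $P$ is *linked* to an earlier $P'$ if
$$J_P\subset J_{P'},\qquad\omega_{P'}\subset\omega_P,\qquad\inf_{J_P}|L_P-L_{P'}|\le W.$$
Then $|L_P-L_{P'}|\le2W$ on $J_P$. Color each top with the least positive integer not used by the earlier tops to which it is linked. Since dyadic cubes are nested, we have:

$(*)$ For fixed $y$ and $\alpha$, consider the tops of one color with $y\in J_P$ and $\alpha\in\omega_P$. Their heights $L_P(y)$ are $W$-separated.

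Let $u$ be a power of two. Among the colors $1,\dots,u$, choose one with the least $\sum|J_P|$, and let $\mathcal R$ be the set of its tops. Then
$$\sum_{R\in\mathcal R}|J_R|\lessapprox|E|/u.$$
Each top of color at least $u$ belongs to $\mathcal R$ or is linked to a member of $\mathcal R$. Attach it to itself, or to one such member. A tile $t$ of a tree attached to $R$ satisfies $I_t\subset J_R$, $a_R\in\omega_t$ and $|L_t(y_t)-L_R(y_t)|\le3W$.

First take $u\sim W^2$. The tiles from all colors $\ge u$ are covered by trees with tops $(I,L_R+k)$, of total measure $\lesssim W\sum|J_R|\lessapprox|E|/W$. They are negligible by (5.4).

The remaining colors fall into $\lessapprox1$ classes $[u,2u)$. Fix one class, and let $\mathbb T_R$ be the set of its tiles attached to $R\in\mathcal R$. Let $U_{R,k}$ be the union of the $I_t$, $t\in\mathbb T_R$, with $\lfloor L_t(y_t)-L_R(y_t)\rfloor=k$. Each attached tree contributes to $O(1)$ values of $k$. So $(*)$, with $\alpha=a_R$, gives
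$$\sum_k1_{U_{R,k}}\lesssim u1_{J_R}.\tag{6.2}$$

**Lemma 6.1.** *If $h_R=\sum_{t\in\mathbb T_R}c_t\varphi_t$ with $|c_t|\le|\gamma_t|$, then for $p=1,2,4$,*
$$\int\|h_R(y,\cdot)\|_{L^p(\mathbb R)}^8\,dy\lesssim u^{8/p}|J_R|.$$

*Proof.* Shear so that $L_R=0$. The tiles at height $k$ form trees whose top cubes $I$ partition $U_{R,k}$. By Lemma 5.4, for fixed $z$ the pairing of such a tree with a function $f(\cdot,z)$ is at most $C\langle z-k\rangle^{-2}|I|\inf_I\widetilde Mf(\cdot,z)$. Here $\widetilde Mf=(M|f|^{16/15})^{15/16}$. Hence
$$|\langle h_R,f\rangle|\lesssim\int\sum_k\langle z-k\rangle^{-2}1_{U_{R,k}}(y)\,\widetilde Mf\,dx.$$
By (6.2), the sum has $L^p_z$ norm $\lesssim u^{1/p}1_{J_R}(y)$. The vector-valued maximal theorem [FS] shows that $\widetilde M$ is bounded on $L^{8/7}_yL^{p'}_z$. Conclude by duality. ∎

### 6.3. The overlap estimate

We identify $R\in\mathcal R$ with the box of base $J_R$, graph $L_R$ and width $5W$. Let $R^*$ be the same box with width $30W$. Put $V=W|E|/u$, so that $\sum|R|\lessapprox V$. The next lemma is a version for hyperplanes of the Lipschitz Kakeya theorem in [LL2].

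**Lemma 6.2.** *The function $\beta^*=\sum_{\mathcal R}1_{R^*}$ satisfies $\|\beta^*\|_2^2\lessapprox V$.*

*Proof.* Run the selection of Section 2 on any subfamily of the $R^*$. Fix a selected $R_0^*$, and consider the later selected boxes $R^*$ which meet it. By (2.4), they satisfy $|a_R-a_{R_0}|\ell(J_R)\ge W$.

For dyadic $\theta$, let $\mathcal R_\theta$ consist of those with $\theta\le|a_R-a_{R_0}|<2\theta$, and let $Z_\theta$ be the union of their bases. Apply (6.1) to the maximal bases. This gives
$$\nu|Z_\theta|\lesssim|\{y\in J_{R_0}:\theta/2\le|a(y,L_{R_0}(y))-a_{R_0}|\le4\theta\}|.$$
Hence $\sum_\theta|Z_\theta|\lesssim\nu^{-1}|J_{R_0}|$.

Partition $Z_\theta$ into maximal dyadic cubes $Q'$ containing no base from $\mathcal R_\theta$. Let $Q$ be the parent of $Q'$, and let $R_1\in\mathcal R_\theta$ be the last box with $J_{R_1}\subset Q$. Every member of $\mathcal R_\theta$ which meets $R_0^*$ over $Q'$ has base containing $Q$, and so comes no later than $R_1$. Over $Q$ it lies within $C\theta\ell(Q)$ of $L_{R_0}$, and so does $R_1^*$. By (2.4), there are $O(\theta\ell(Q)/W)$ such boxes. Each meets $R_0^*$ over $Q$ in measure $O(W^2|Q|/(\theta\ell(Q)))$. Summing over $Q'$ and $\theta$,
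$$\sum_{R\text{ later}}|R^*\cap R_0^*|\lesssim W\sum_\theta|Z_\theta|\lesssim\nu^{-1}|R_0^*|.$$

The selected boxes therefore satisfy $\|\sum1_{R^*}\|_2^2\lesssim\nu^{-1}\sum|R^*|$. Together with (2.3), this shows that $\mathcal Nf=\sup_R1_{R^*}|R^*|^{-1}\int_{R^*}|f|$ has weak $L^2$ norm $O(\nu^{-1/2})$.

The sets $E_R=R^*\cap\{y\in Y_R\}$ have measure $\gtrsim\nu|R^*|$. They also have bounded overlap. Indeed, if $x\in E_R$, then $\operatorname{dist}(a(x),\omega_R)\le W/D$, whereas $\ell(\omega_R)\gtrsim W^2/D$. So $\omega_R$ contains a vertex of the cube $a(x)+[-2W/D,2W/D]^d$, and $(*)$ applies. Therefore
$$\int|f|\beta^*\lesssim\nu^{-1}\int_{\bigcup E_R}\mathcal Nf\lesssim\nu^{-3/2}\|f\|_2\Big(\sum|R|\Big)^{1/2}.\qquad∎$$

### 6.4. Separation by random sampling

Say that $R'\ne R$ *shadows* $t\in\mathbb T_R$ if $I_t\subset J_{R'}$ and $|L_R-L_{R'}|\le20W$ on $I_t$. Call $t$ *crowded* if at least $b_1$ boxes shadow it.

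Let $Z_R$ be the union of the cubes of the crowded tiles of $\mathbb T_R$. Then $\beta^*\ge b_1$ on $R\cap\{y\in Z_R\}$, so Lemma 6.2 gives $W\sum|Z_R|\lessapprox V/b_1$. By (6.2), the crowded tiles are covered by trees of total measure $\lesssim u\sum|Z_R|\lessapprox|E|/b_1$. These implicit constants do not depend on $b_1$. Take $b_1$ to be a sufficiently large power of $\log H$. Then (5.4) shows that the crowded tiles of all classes together are negligible.

Now choose each $R\in\mathcal R$ independently with probability $1/b_1$. *Keep* an uncrowded tile $t\in\mathbb T_R$ if $R$ is chosen and no box shadowing $t$ is chosen. This has probability $p_t\ge1/(4b_1)$. Thus
$$\sum_{t\text{ uncrowded}}\gamma_t\varphi_t=4b_1\,\mathbb Eh,\qquad h=\sum_{t\text{ kept}}\frac{\gamma_t}{4b_1p_t}\varphi_t.$$
The coefficients of $h$ are at most $|\gamma_t|$ in modulus.

Fix an outcome. Let $\mathcal R_0$ be the set of boxes with a kept tile, and write $h=\sum_{\mathcal R_0}h_R$. No kept tile is shadowed by a member of $\mathcal R_0$. In particular, distinct intersecting boxes $R,R'\in\mathcal R_0$ satisfy
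$$|a_R-a_{R'}|\min(\ell(J_R),\ell(J_{R'}))\ge W/\sqrt d,\tag{6.3}$$
since otherwise the larger would shadow every tile of the smaller.

**Proposition 6.3.** *If $H\lessapprox H'\le H$, then*
$$\int(|h|-H')_+\lessapprox e^{-\frac12\sqrt{\log H}}H^{-1}|E|.$$

This implies Proposition 3.2. Indeed, we have written $T^*g$ as a function bounded by $H/10$, plus negligible terms, plus $k\lessapprox1$ terms of the form $4b_1\mathbb Eh$. Take $H'=H/(16kb_1)$. By convexity and Chebyshev's inequality, the sum of the last terms exceeds $H/2$ on a set of measure $\lessapprox e^{-\frac12\sqrt{\log H}}H^{-2}|E|$.

## 7. Clusters of directions

### 7.1. An inequality for exponential sums

The next lemma improves the Hausdorff–Young exponent $4/3$ for short sums. See [Sh] for integer frequencies and [OAI] for real ones.

**Lemma 7.1.** *Let $b\ge2$, $0<\epsilon\le c/\log b$ and $p_0=\frac43(1+\epsilon)$, where $c$ is a small absolute constant. If $(a_i)$ are at most $b$ points of $\mathbb R^d$ which are $1$-separated, then*
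$$\frac1{|B(0,\varrho)|}\int_{B(0,\varrho)}\Big|\sum c_ie(a_i\cdot s)\Big|^4ds\le(1+Cb^6/\varrho)\|(c_i)\|_{\ell^{p_0}}^4.$$

*Proof.* By choosing a random direction, find $w$ with $|w|\lesssim b^2$ such that the numbers $\alpha_i=w\cdot a_i$ are $1$-separated. Expand the fourth power. A quadruple with $|\alpha_i+\alpha_k-\alpha_j-\alpha_l|\ge\frac12$ contributes $O(b^2/\varrho)\max|c_i|^4$.

Let $\mathcal Q$ be the set of the other quadruples. Normalize so that $p_i=|c_i|^{4/3}$ has sum $1$. We must prove
$$\Sigma:=\sum_{\mathcal Q}(p_ip_jp_kp_l)^{3/4}\le\Big(\sum p_i^{1+\epsilon}\Big)^{3/(1+\epsilon)}.\tag{7.1}$$

Any three indices of a quadruple in $\mathcal Q$ determine the fourth. There are three types of quadruples. Either $\{i,k\}=\{j,l\}$, or $\alpha_j,\alpha_l$ lie strictly between $\alpha_i$ and $\alpha_k$, or $\alpha_i,\alpha_k$ lie strictly between $\alpha_j$ and $\alpha_l$.

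Let $X,Y,Z$ be independent, taking the value $\alpha_i$ with probability $p_i$. Let $\pi_1$ be the probability that $Y$ lies strictly between $X$ and $Z$. Let $\pi_2$ be the probability that $Y$ lies outside the closed interval which they span. Apply Hölder's inequality to the four products of three factors among $p_i,p_j,p_k,p_l$. The first type then contributes at most $1-\pi_1-\pi_2$, and each of the others at most $\sqrt{\pi_1\pi_2}$.

Write $\max p_i=1-r$. By symmetry, $\pi_2\ge2\pi_1$ and $\pi_2\ge\frac13(1-\sum p_i^3)\ge r/3$. Hence
$$\Sigma\le1-(\sqrt{\pi_2}-\sqrt{\pi_1})^2\le1-r/36.$$
The right side of (7.1) is at least $b^{-3\epsilon}$. This settles the case $r\ge40^{-4}$.

For smaller $r$, use $\pi_1\le r^2$ and $\pi_2\le3r$, and compute the first type exactly:
$$\Sigma\le2\Big(\sum p_i^{3/2}\Big)^2-\sum p_i^3+4r^{3/2}\le(1-r)^3+10r^{3/2}.$$
By convexity, the right side of (7.1) is at least
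$$\big((1-r)^{1+\epsilon}+b^{-\epsilon}r^{1+\epsilon}\big)^{3/(1+\epsilon)}\ge(1-r)^3+\tfrac14r^{5/4}.$$
Since $10r^{3/2}\le\frac14r^{5/4}$, the proof is complete. ∎

We apply the lemma with $\epsilon=(\log H)^{-1/2}$, which is allowed because $b\lessapprox1$. Put $q=4/p_0-1$, so that $q\le2-2\epsilon$.

### 7.2. The exceptional set

Let $\mathcal S(x)=\{R\in\mathcal R_0:x\in R\}$ and $\beta=\#\mathcal S\le\beta^*$. Distances between boxes will mean distances between their slopes. These are nonzero within $\mathcal S(x)$, by (6.3).

Let $X_1$ be the set of $x$ such that, for some $\theta$, the family $\mathcal S(x)$ contains $b$ boxes with all mutual distances in $[\theta/K,\theta]$. Let $X_2$ be the union of the sets $(1+W^{-1/4})R\setminus(1-W^{-1/4})R$, the dilations being about the center of $R$. Put $X=X_1\cup X_2$.

**Lemma 7.2.** *We have $|X|\lessapprox H^{-100}V$.*

*Proof.* The bound for $X_2$ is clear. Fix $R_0$, and consider the points of $X_1$ at which $R_0$ has the largest base among the $b$ boxes. Partition $\mathbb R^d\setminus\{a_{R_0}\}$ into cubes $Q$ with $\ell(Q)\sim W^{-1/2}\operatorname{dist}(Q,a_{R_0})$. Put
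$$Y_Q=\{y\in J_{R_0}:a(y,L_{R_0}(y))\in Q\}.$$
Let $R$ be one of the other $b-1$ boxes at $x=(y,z)$. By (6.1) and (6.3), $Y_R$ is covered by $O(1)$ sets $Y_Q$ with $Q$ within $CW^{-1/2}\theta$ of $a_R$. For one of them, $M1_{Y_Q}(y)\gtrsim\nu$.

Different boxes give different cubes, because $W^{-1/2}\ll K^{-1}$. Thus $\sum_Q(M1_{Y_Q}(y))^2\gtrsim\nu^2b\ge\log^2H$. Apply (2.2) and sum over $R_0$. ∎

### 7.3. The cluster tree

Let $\mathcal C$ be a set of at least two boxes with distinct slopes. Put
$$\lambda(\mathcal C)=\max_{\emptyset\ne\mathcal A\subsetneq\mathcal C}\operatorname{dist}(\mathcal A,\mathcal C\setminus\mathcal A).$$
Then $\operatorname{diam}\mathcal C\le\lambda(\mathcal C)\,\#\mathcal C$. The *$r$-components* of $\mathcal C$ are the components of the graph which joins boxes at distance less than $r$.

Call $\mathcal C$ *regular* if, for some $r\in[\lambda(\mathcal C)/K_1,\lambda(\mathcal C)]$, it has at most $b$ $r$-components, each of diameter at most $r/K_0$. In that case fix such an $r=r(\mathcal C)$. Otherwise put $r(\mathcal C)=\lambda(\mathcal C)$. The *children* of $\mathcal C$ are its $r(\mathcal C)$-components. There are at least two, and they depend only on $\mathcal C$.

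Starting from $\mathcal S(x)$, we obtain a tree of *nodes* whose leaves are single boxes. Let $\Omega_{\mathcal C}$ be the set of $x$ at which $\mathcal C$ is a node. We record that
$$\emptyset\ne\mathcal A\subset\mathcal S(x),\quad\operatorname{dist}(\mathcal A,\mathcal S(x)\setminus\mathcal A)>K_1\operatorname{diam}\mathcal A\quad\Longrightarrow\quad x\in\Omega_{\mathcal A}.\tag{7.2}$$
Indeed, every node $\mathcal C\supsetneq\mathcal A$ has $r(\mathcal C)>\operatorname{diam}\mathcal A$, so $\mathcal A$ lies in one of its children.

For regular $\mathcal C$, fix $R_{\mathcal C}\in\mathcal C$. Put $\varrho_{\mathcal C}=K_0^{1/2}/r(\mathcal C)$ and $\tilde s=(s,a_{R_{\mathcal C}}\cdot s)$.

**Lemma 7.3.** *Let $2\le\#\mathcal C\le H^4$ and $x=(y,z)\in\Omega_{\mathcal C}\setminus X$. Then $\mathcal C$ is regular. For $|s|\le\varrho_{\mathcal C}$ we have $x+\tilde s\in\Omega_{\mathcal C}$, and*
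$$\|h_R(y+s,\cdot)-h_R(y,\cdot-a_R\cdot s)\|_{L^2(\mathbb R)}\lesssim K_0^{-1},\qquad R\in\mathcal C.\tag{7.3}$$

*Proof.* Write $\lambda=\lambda(\mathcal C)$ and $\theta=\operatorname{diam}\mathcal C\le H^4\lambda$.

*Regularity.* Since $x\notin X_1$, a maximal $\lambda K_1^{-2}$-separated subset of $\mathcal C$ has fewer than $b$ elements. Their mutual distances miss one of the intervals $(rK_0^{-2},rK_0]$, where $r=\lambda K_0^{-3j-1}$ and $0\le j<b^2$. For this $r$, every distance in $\mathcal C$ is at most $r/K_0$ or at least $r$. So $\mathcal C$ is regular. Note also that $\varrho_{\mathcal C}\le K/\theta$.

*Stability.* Let $R\in\mathcal R_0$ be within distance $K\theta$ of $R_{\mathcal C}$. Suppose first that $x\in R$. By (6.3), applied to $R$ and a different member of $\mathcal C$, we have $\ell(J_R)\gtrsim W/(K\theta)$. In the affine coordinates in which $R$ is a unit cube, $\tilde s$ therefore has length $O(K^2/W)$. Since $x\notin X_2$, we get $x+\tilde s\in R$. In particular $x+\tilde s\in R_{\mathcal C}$.

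Conversely, suppose that $x+\tilde s\in R$. Then $R$ meets $R_{\mathcal C}$, and the same argument gives $x\in R$. Thus $\mathcal S(x)$ and $\mathcal S(x+\tilde s)$ agree within distance $K\theta$ of $R_{\mathcal C}$.

Consider the shells $\theta(4K_1)^j<|a-a_{R_{\mathcal C}}|\le\theta(4K_1)^{j+1}$, for $0\le j<2b$. One of them contains no slope from $\mathcal S(x)$, since otherwise taking a box from every other shell would put $x$ in $X_1$. Let $\mathcal A\supset\mathcal C$ be the part of $\mathcal S(x)$ enclosed by this shell. By (7.2), $\mathcal A$ is a node at both $x$ and $x+\tilde s$. The nodes below $\mathcal A$ depend only on $\mathcal A$, so $x+\tilde s\in\Omega_{\mathcal C}$.

*Proof of (7.3).* Take $R'\in\mathcal C\setminus\{R\}$. By (6.3) and $x\notin X_2$, the ball $B(y,\varrho')$ with $\varrho'=cW^{3/4}/\theta$ lies in $J_{R'}$. On this ball $|L_R-L_{R'}|\le20W$. It therefore contains no $I_t$ with $t$ a kept tile of $\mathbb T_R$.

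We have $|c_t|\lesssim|I_t|^{1/2}$ for the coefficients of $h_R$, and $|a_t-a_R|\lesssim1/\ell_t$. Over $B(y,\varrho'/2)$, the tiles of scale $\ell$ therefore contribute at most
$$C\ell^{-1}\min(1,\ell/\varrho')^2\langle(z-L_R)/W\rangle^{-2}$$
to $|(\nabla_y+a_R\partial_z)h_R|$. Sum over $\ell$ and integrate along the segment. The left side of (7.3) is $\lesssim|s|W^{1/2}/\varrho'\lesssim KW^{-1/4}\le K_0^{-1}$. ∎

### 7.4. The fourth moment

For a nonempty set of boxes $\mathcal C$, put $h_{\mathcal C}=\sum_{R\in\mathcal C}h_R$ and
$$\Phi_{\mathcal C}(y)=\frac{\|h_{\mathcal C}(y,\cdot)\|_{L^2(\mathbb R)}^4}{(\#\mathcal C)^q}.$$

**Lemma 7.4.** *We have* $\displaystyle\int_{1\le\beta\le H^4}\Phi_{\mathcal S(x)}(y)\,dx\lessapprox u^2V$.

*Proof.* Put $N_R=u^2+M\Phi_{\{R\}}$. By Lemma 6.1, $\int_RN_R^2\,dx\lesssim u^4|R|$.

For $2\le\#\mathcal C\le H^4$, let $\Delta_{\mathcal C}=\Phi_{\mathcal C}-\sum_i\Phi_{\mathcal C_i}$, where $\mathcal C_i$ are the children of $\mathcal C$. Then $|\Delta_{\mathcal C}|$, and its averages over balls centered at $y$, are at most $CH^{12}\sum_{R\in\mathcal C}N_R(y)$.

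Telescope from the maximal nodes of cardinality at most $H^4$ down to the leaves. The integral in the statement is at most
$$\sum_R\int_R\Phi_{\{R\}}+\sum_{2\le\#\mathcal C\le H^4}\int_{\Omega_{\mathcal C}}\Delta_{\mathcal C}.$$
The first sum is $\lessapprox u^2V$.

Let $\mathbb E_s$ denote the average over $|s|\le\varrho_{\mathcal C}$. We claim that, for $x\in\Omega_{\mathcal C}\setminus X$,
$$\mathbb E_s\Delta_{\mathcal C}(y+s)\lesssim H^{-10}\sum_{R\in\mathcal C}N_R(y).\tag{7.4}$$
Choose one slope $a_i$ from each child, and put $F_i=h_{\mathcal C_i}(y,\cdot)$. The $a_i$ are $r(\mathcal C)$-separated. For $R\in\mathcal C_i$ we have $|a_R-a_i||s|\le K_0^{-1/2}$. All the functions have vertical spectrum in $[\frac1{16},\frac12]$. So (7.3) and Plancherel's theorem give
$$\sum_i\|h_{\mathcal C_i}(y+s,\cdot)-F_i(\cdot-a_i\cdot s)\|_2\lesssim K_0^{-1/2}\sum_{R\in\mathcal C}(1+\|h_R(y,\cdot)\|_2).\tag{7.5}$$

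Apply Plancherel's theorem, Minkowski's inequality, and Lemma 7.1 for each $\tau$ after rescaling. This gives
$$\mathbb E_s\Big\|\sum_iF_i(\cdot-a_i\cdot s)\Big\|_2^4\le(1+K_0^{-1/4})\Big(\int\|(\widehat F_i(\tau))_i\|_{\ell^{p_0}}^2d\tau\Big)^2.$$
Since $p_0\le2$, Minkowski's and Hölder's inequalities bound the square on the right by
$$\Big(\sum_i\|F_i\|_2^{p_0}\Big)^{4/p_0}\le(\#\mathcal C)^q\sum_i\frac{\|F_i\|_2^4}{(\#\mathcal C_i)^q}.$$
The main terms in $\mathbb E_s\Delta_{\mathcal C}(y+s)$ thus have a nonpositive sum. The errors, from (7.5) and from the factor $1+K_0^{-1/4}$, are $O(K_0^{-1/4}H^{12}\sum N_R)$. This proves (7.4).

By Lemma 7.3, the translate $(\Omega_{\mathcal C}\setminus X)+\tilde s$ lies in $\Omega_{\mathcal C}$. Using the lemma also for $-s$, we see that the rest of $\Omega_{\mathcal C}$ is contained in the union of $\Omega_{\mathcal C}\cap X$ and its translate by $\tilde s$. Change variables and average in $s$. With (7.4), we get
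$$\int_{\Omega_{\mathcal C}}\Delta_{\mathcal C}\lesssim\int_{\Omega_{\mathcal C}}(H^{-10}+H^{12}1_X)\sum_{R\in\mathcal C}N_R.$$
This also holds for irregular $\mathcal C$, since then $\Omega_{\mathcal C}\subset X$.

At each point, a box belongs to at most $H^4$ of the nodes considered. The sum over $\mathcal C$ is therefore at most a constant times
$$\sum_R\int_RN_R+H^{16}\Big(\sum_R\int_RN_R^2\Big)^{1/2}\big(|X|^{1/2}\|\beta\|_2\big)^{1/2}.$$
By Lemmas 6.2 and 7.2, this is $\lessapprox u^2V$. ∎

### 7.5. Proof of Proposition 6.3

Let $R^-$ be the box $R$ with its width reduced to $4W$, and put $h^{\rm err}=\sum_R|h_R|1_{\mathbb R^n\setminus R^-}$. If $P$ is attached to $R$, then $\Lambda P\subset R^-$. So Lemma 5.4 gives $\|h^{\rm err}\|_1\lesssim H^{-10}|E|$.

If $x=(y,z)$ and $|z'-z|\le W$, then $|h-h_{\mathcal S(x)}|\le h^{\rm err}$ at $(y,z')$. Averaging over $z'$ gives
$$\int(|h|-H')_+\le\|h^{\rm err}\|_1+\frac1W\int\Big[\int_{\mathbb R}(|h_{\mathcal S(x)}(y,z')|-H')_+\,dz'\Big]dx.$$
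We split the last term according to the value of $\beta(x)$. Recall that $uV/W=|E|$.

*The region $\beta\le H^{1/2}$.* The bracket is at most $H'^{-3}H^{3/2}\sum_{R\in\mathcal S(x)}\|h_R(y,\cdot)\|_4^4$. By Lemma 6.1, the contribution is $\lessapprox H^{-3/2}|E|$.

*The region $\beta>H^4$.* The bracket is at most $\sum_{R\in\mathcal S(x)}\|h_R(y,\cdot)\|_1$. By the Cauchy–Schwarz inequality and Lemmas 6.1 and 6.2, the contribution is
$$\lessapprox W^{-1}(u^2V)^{1/2}\Big(\int_{\beta>H^4}\beta\Big)^{1/2}\lessapprox H^{-2}|E|.$$

*The region $H^{1/2}<\beta\le H^4$.* The bracket is at most $H'^{-1}\Phi_{\mathcal S(x)}^{1/2}\beta^{q/2}$. In this region $\beta^q\le H^{-\epsilon}\beta^2=e^{-\sqrt{\log H}}\beta^2$. By Lemmas 7.4 and 6.2, the contribution is
$$\lessapprox(HW)^{-1}(u^2V)^{1/2}\big(e^{-\sqrt{\log H}}V\big)^{1/2}=e^{-\frac12\sqrt{\log H}}H^{-1}|E|.$$

This proves Proposition 6.3. Propositions 3.2 and 3.3 and Theorem 1.1 follow. ∎

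## 8. Complements

It remains to prove the negative part of Theorem 1.3. We adapt the choice of signs used for maximal multipliers in [CGHS].

Let $\psi$ be smooth and radial, supported in $\{\frac12<|\eta|<2\}$ and equal to $1$ on $\{\frac34\le|\eta|\le\frac32\}$. For large $k$ and signs $\kappa=(\kappa_j)_{k<j\le2k}$, put $m^\kappa=\sum_j\kappa_j\psi(4^j\cdot)$. Choose $2^k$ hyperplanes $\sigma_\kappa$ which are $64^{-k}$-separated and lie within $32^{-k}$ of $e_n^\perp$. Define
$$m_\sigma=ck^{-s}\sum_\kappa\big(1-3\cdot64^k\operatorname{dist}(\sigma,\sigma_\kappa)\big)_+m^\kappa.$$
Then $\|m_\sigma-m_\rho\|_{\mathcal M_A}\lesssim ck^{-s}\min(1,64^k\operatorname{dist}(\sigma,\rho))$. So (1.1) holds when $c$ is small, independently of $k$.

Choose $\tau_0$ so that the symbol of $P_0$ does not vanish at $\tau_0e_n$, and put $\xi_j=4^{-j}e_1+\tau_0e_n$. Take a Schwartz function $\phi$ with compact spectrum and $\phi(0)=1$. For large $r$, set
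$$F(x)=\phi(x/r)\sum_{k<j\le2k}e(\xi_j\cdot x).$$
Then $F=P_0f$, with $\|f\|_p\lesssim\|F\|_p\lesssim_pk^{1/2}r^{n/p}$ by lacunarity. On the other hand,
$$\sup_\kappa|T_{m_{\sigma_\kappa}}F(x;\sigma_\kappa,O)|=ck^{-s}|\phi(x/r)|\sup_\kappa\Big|\sum_j\kappa_je(\xi_j\cdot x)\Big|\ge\tfrac c2k^{1-s}|\phi(x/r)|.$$
The weak $L^p$ norm of (1.2) is therefore at least a constant times $k^{1/2-s}$. This is unbounded when $s<\frac12$. ∎
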